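\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[height=22.7cm,width=16.5cm,hmarginratio={1:1}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{example}{Example}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bt}{{\bf t}}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ai}{\operatorname{Ai}}

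\begin{document}

\title{Resurgence of the genus expansion of semisimple Frobenius manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the genus expansion of a semisimple Frobenius manifold with integer Stokes matrix and real
spectrum is resurgent, and that the singularities of its Borel transform lie over integer combinations of
special values of periods. The result covers the free energy, the descendant correlators and the $k$-point
functions. It applies to the Gromov--Witten theory of all projective spaces, Grassmannians, toric Fano
manifolds and del Pezzo surfaces, and to all isolated hypersurface singularities. The proof uses neither
a Lax pair nor a compact spectral curve. We write Givental's formula as a Coulomb gas, reduce its Borel
transform to finite-dimensional integrals, and continue these by letting colliding particles merge.
\end{abstract}

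\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Statements of the main results}

\subsection{The genus expansion}
Let $H$ be the tangent space to an $r$-dimensional Frobenius manifold \cite{Du} at a point $\bt$.
Denote by $(\,,)$ the metric, by $e$ the unit, by $U$ the multiplication by the Euler vector field, and by
$V$ the skew-symmetric grading operator, so that $Ve=-\frac d2e$ for charge $d$. We always assume that
the eigenvalues $u_1,\dots,u_r$ of $U$ are distinct. Let $e_i$ be orthonormal eigenvectors; the numbers
$h_i=(e,e_i)$ are non-zero. Define $R(z)=1+R_1z+\cdots$ by $[R_{k+1},U]=(k+V)R_k$, and put
$$
q_i(z)=\sum_{k\ge0}q_{i,k}z^k=R(-z)e_i\,,\qquad
\sum_{k,l\ge0}E^{ij}_{kl}z^kw^l=\frac{\delta_{ij}-(q_i(z),q_j(w))}{z+w}\,.
$$
Let $\tau(T)$, $T(z)=\sum T_kz^k$, be the Witten--Kontsevich tau-function. Let $\tau_i$ be obtained from it by
multiplying the $n$-point intersection numbers of genus $g$ by $(\e/h_i)^{2g-2+n}$. For $a\in H[[z]]$ the
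{\it ancestor correlators} are given by Givental's formula \cite{Gi}
\beq\label{giv}
Z(a;\e):=\exp\sum_{2g-2+k>0}\frac{\e^{2g-2+k}}{k!}\la a,\dots,a\ra_{g,k}
=\exp\Bigl(\frac12\sum E^{ij}_{kl}\frac{\p^2}{\p T^i_k\p T^j_l}\Bigr)\prod_{i=1}^r\tau_i(T^i)\,,
\eeq
where the right-hand side is evaluated at $T^i(z)=(q_i(z),a(z))+\e^{-1}z\bigl(h_i-(q_i(z),e)\bigr)$.
For quantum cohomology these are the ancestor Gromov--Witten (GW) correlators \cite{Te,CI}.

By an {\it insertion} we mean either a polynomial $a\in H[z]$ or a series
\beq\label{ins}
a(z)=\sum_{l\ge0}(-z)^l\,\p_\lambda^{l+1}I(\lambda)\,,\qquad (\lambda-U)\,\p_\lambda I=-\bigl(\tfrac12+V\bigr)I\,,
\eeq
evaluated at a {\it marked point} $\lambda\ne u_1,\dots,u_r$ (cf.~\cite{Mi1}).
For $k\ge0$ insertions we study the {\it genus expansion}
\beq\label{F}
F(a_1,\dots,a_k;\e)=\sum_{g:\ 2g-2+k>0}\e^{2g-2+k}\,\la a_1,\dots,a_k\ra_{g,k}\,.
\eeq
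For $k=0$ this is the free energy $\sum_{g\ge2}\e^{2g-2}F_g(\bt)$. Polynomial insertions give all descendant
correlators at $\bt$ \cite{KM}, and the insertions \eqref{ins} give the $k$-point functions.

For $\PP^1$, Dubrovin, Yang and Zagier \cite{DYZ} identified the $k$-point functions with the asymptotic
expansions of explicit combinations of Bessel functions. They viewed these as a non-perturbative
form of the theory, and proposed to study the Stokes phenomenon of GW invariants in $\e$. For other targets
there is a prior question: does the series \eqref{F} have a well-defined Stokes phenomenon at all?
The answer is expressed in terms of periods.

\subsection{Periods}\label{periods}
Let $P\subset\CC$ consist of the $u_i$ and the marked points, and let $X=\CC\setminus P$. Near $u_i$ write
$x=u_i+\zeta^2/2$, and put $p_k(\zeta)=2\zeta^{2k+1}/(2k+1)!!$, so that $\p_xp_k=p_{k-1}$ and $p_{-1}=2/\zeta$.
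The recursion for $R$ says that $\alpha_i=\sum_kq_{i,k}\,p_{k+1}(\zeta)$ solves the Fuchsian system
\beq\label{fuchs}
(x-U)\,\p_x\gamma=\bigl(\tfrac32-V\bigr)\gamma\,.
\eeq
In particular $\alpha_i$ converges. We recall some standard facts \cite{BJL,Du}. The pairing
$\gamma\cdot\beta=\bigl(\p_x^2\gamma,(x-U)\p_x^2\beta\bigr)$ of two solutions is constant, and
$\alpha_i\cdot\alpha_i=2$. The monodromy around $u_i$ is the reflection
$\gamma\mapsto\gamma-(\gamma\cdot\alpha_i)\alpha_i$. If the $\alpha_i$ are continued to a base point along a
distinguished system of paths, their Gram matrix is $\mathsf S+\mathsf S^T$, where $\mathsf S$ is the Stokes
matrix.

Suppose that $\mathsf S$ has integer entries. Then the continuations of the $\alpha_i$ generate a local system
$\Lambda$ of finitely generated abelian groups on $X$, with an even integral pairing. We call its elements
{\it charges}, and call a charge {\it admissible} if $\gamma\cdot\gamma\le2$. The {\it period} of $\gamma$ is the
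multivalued function $S_\gamma(x)=(\gamma(x),e)$. We write $S_i=S_{\alpha_i}=\frac23h_i\zeta^3+\cdots$.

\begin{defi}
The {\it special values} are the critical values of the periods of admissible charges, the limits of these
periods at the points of $P$, and their finite limits along rays going to infinity.
Let $\Omega\subset\CC$ be the additive group that they generate. It is countable.
\end{defi}

\subsection{Resurgence}
The Borel transform of $\sum c_k\e^k$ is $\sum_{k\ge1}c_ks^{k-1}/(k-1)!$. We use \'Ecalle's notion of
resurgence \cite{Ec} in the form given by Kamimoto and Sauzin \cite[Definition 2.18]{KS}, which is
essentially that of~\cite{CNP}.

\begin{defi}
A series is {\it resurgent, with singularities over $\Omega$}, if its Borel transform converges near $0$ and
has the following property. For all $L,M>0$ there is a finite set $\Omega_{L,M}\subset\Omega$ such that the
Borel transform continues analytically along every path from $0$ that has length $<L$, has total absolute
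curvature $<M$, and avoids $\Omega_{L,M}$ after leaving $0$.
\end{defi}

\begin{thm}\label{main}
Suppose that the Stokes matrix has integer entries and that $V$ has real eigenvalues. Then for all $k\ge0$
and all insertions the genus expansion $F(a_1,\dots,a_k;\e)$ is resurgent, with singularities over $\Omega$.
\end{thm}

\noindent The proof occupies Sections \ref{gas}--\ref{proof}.
Dubrovin's conjecture identifies $\mathsf S$ with the Euler matrix of an exceptional collection, so it predicts
the hypotheses for every Fano manifold with semisimple quantum cohomology. They are known for
projective spaces \cite{Gu}, Grassmannians \cite{GGI}, toric Fano manifolds \cite{FZ}, quadrics \cite{HK} and
del Pezzo surfaces \cite{HKLS}. For a singularity, $\mathsf S$ is the Seifert matrix and the spectrum is rational.

\begin{cor}
The genus expansions of the GW theory of these manifolds, and those of the Frobenius manifold of any
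isolated hypersurface singularity, are resurgent at every point with distinct canonical coordinates.
\end{cor}

\begin{example}
For $\PP^1$ at $\bt=0$, the stable part of the $k$-point function $F_k(\lambda_1,\dots,\lambda_k;0;\e,1)$
of~\cite{DYZ} is a series \eqref{F} with marked points $\lambda_j$. The periods are the integer combinations of
$2\pi ix$ and $S_1(x)=2x\operatorname{arccosh}(x/2)-2\sqrt{x^2-4}$. So $\Omega$ is generated by $4\pi i$, the
$2\pi i\lambda_j$ and the $S_1(\lambda_j)$. Up to a factor $2$, the $S_1(\lambda_j)$ are the Debye exponents of
the Bessel functions of \cite{DYZ}.
\end{example}

\begin{example}
Let $N_{g,d}$ be the number of irreducible plane curves of genus $g$ and degree $d$ through $3d-1+g$ general
points. For $\PP^2$, Theorem \ref{main} gives the resurgence of
\beq\label{P2}
\sum_{g\ge2}\e^{2g-2}F_g\,,\qquad F_g=\sum_{d\ge1}N_{g,d}\,e^{dt_1}\frac{t_2^{\,3d-1+g}}{(3d-1+g)!}\,.
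\eeq
\end{example}

The following statement, proved in Section \ref{remarks}, shows that singularities do occur in this example.

\begin{prop}\label{div}
For real $t_1$ and small $t_2>0$, the Borel transform of \eqref{P2} has a finite radius of convergence.
\end{prop}

\subsection{Earlier work and the method of proof}
Resurgence of genus expansions, with Borel singularities at periods, has long been conjectured in
topological string theory; see \cite{DMP,KoS} and \cite[Appendix C]{IILZ}. The convergence of the Borel
transform near $0$ was proved for topological recursion by Borot, Eynard and Giacchetto \cite{BEG}.
The results on continuation known to us rest on closed formulas or on linear differential equations.
Examples are hypergeometric curves \cite{IK}, Airy-type correlators \cite{EGGGL}, WKB solutions
\cite{Ni}, and Borel summation for the six Painlev\'e equations \cite{ALM}.
These tools are not available for $\PP^n$, $n\ge2$. The spectral curves recently found for these targets by
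Xiong and Zhou \cite{XZ} are open surfaces.

We replace each factor in \eqref{giv} by a gas of particles on three rays. This idea is related to the dressed
twist fields of Kostov and Orantin \cite{KO}, and most closely to the Fredholm determinants on spectral
networks of Hao and Neitzke \cite{HN}. The particles interact through the phase factors of the vertex operators
of Givental and Milanov \cite{Gi2,Mi2}. The Borel transform is the density of the total action of the gas.
We continue it by moving the particles with vector fields of the kind used by Sauzin for convolution
products \cite{Sa}.

There are two difficulties. First, infinitely many particles accumulate at each $u_i$. We separate finitely many
of them by a threshold that depends on the configuration. Second, particles collide, and the monodromy
group is infinite. Here integrality is used twice. It makes the interaction meromorphic, so that a collision
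produces only a residue, that is, a merged particle (compare the creation of walls in \cite{GMN}).
It also gives a lower bound for the action needed to move a particle.

\subsection{Organization of the paper}
Section \ref{gas} constructs the gas. Section \ref{borel} reduces the Borel transform to finite-dimensional
integrals. Section \ref{motion} controls the motion of the particles, and Section \ref{proof} completes the proof
of Theorem \ref{main}. Section \ref{remarks} contains the proof of Proposition \ref{div} and some open problems.

\section{Coulomb gas approach to Givental's formula}\label{gas}

\subsection{A regularized determinant}
Let $\Sigma$ be the union of the three rays $z^3>0$, oriented outwards, and let $\mathsf j=e^{2\pi i/3}$. On finite
configurations in $\Sigma$ consider the measure with $n$-particle part
$$
d\mu=\frac1{n!}\prod_{a<b}\Bigl(\frac{z_a-z_b}{z_a+z_b}\Bigr)^2\prod_{a=1}^n\frac{dz_a}{4\pi z_a}\,.
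$$
Let $K$ be the operator on $L^2(\Sigma)$ with kernel $dw/2\pi(z+w)$. Let $1_\eta$ and $f_0$ be the indicator
functions of $|z|>\eta$ and $|z|\le1$. By Cauchy's determinant formula,
$\int_{|z_a|>\eta}\prod f(z_a)\,d\mu=\det(1+1_\eta Kf1_\eta)$.
We denote by $\la\,\cdot\,\ra_\eta$ the integral over the configurations with all $|z_a|>\eta$, divided by
$\det(1+1_\eta Kf_01_\eta)$. Its limit as $\eta\to0$ is denoted by $\la\,\cdot\,\ra$. For $j\in\ZZ$ let $[f]_j$ be
the supremum of $|f-f_0|$ on $2^{j-1}<|z|\le2^j$.

\begin{lemma}\label{det}
On the space of $f$ with $\sum_j[f]_j<\infty$, the limit $\D(f)=\la\prod f(z_a)\ra$ exists and is holomorphic
in $f$. There is an absolute constant $C$ such that
$$
\log\Bigl|\Bigl\la\prod f(z_a)\Bigr\ra_\eta\Bigr|\le C\sum_j\Bigl(\log(1+[f]_j)+\log^2(1+[f]_j)\Bigr)\,.
$$
\end{lemma}

\begin{proof}
The operator $K$ commutes with dilations and with rotation by $\mathsf j$. On the three eigenspaces of the
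rotation, the Mellin transform turns it into multiplication by
$$
\frac{(-1)^k}{2\sin\frac\pi3(k+\frac12+iy)}\,,\qquad k=0,1,2,\quad y\in\RR\,.
$$
These functions are bounded and have real part $\ge-\frac12$. So for $0\le f\le1$ the operator
$1+f^{1/2}Kf^{1/2}$ has real part $\ge\frac12$. For such $f$ the operators $1+1_\eta Kf1_\eta$, $\eta\ge0$,
therefore have uniformly bounded inverses, which converge strongly as $\eta\to0$. For general $f$ we have
$$
\Bigl\la\prod f(z_a)\Bigr\ra_\eta=\det\bigl(1+(1+1_\eta Kf_01_\eta)^{-1}1_\eta K(f-f_0)1_\eta\bigr)\,.
$$
Let $K_j$ be the restriction of $K$ to functions supported in $2^{j-1}<|w|\le2^j$. Its kernel is an analytic
$L^2(\Sigma)$-valued function of $w$ on three compact segments. By polynomial approximation its $k$th singular
value is at most $Ce^{-ck}$, and by dilation invariance the constants do not depend on $j$. Hence
$K(f-f_0)$ is of trace class and the limit exists. The inequality
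$|\det(1+\sum A_j)|\le\prod\det(1+|A_j|)$ \cite{SS} bounds the determinant by
$\prod_{j,k}(1+C[f]_je^{-ck})$, which gives the estimate.
\end{proof}

\begin{prop}\label{WK}
As formal series in $T$,
$$
\tau(T)=\D\bigl(e^{-2z^3/3+\sum T_kp_k(z)}\bigr)\big/\D\bigl(e^{-2z^3/3}\bigr)\,.
$$
Moreover $\D(f(\cdot/\lambda))=\lambda^{1/8}\,\D(f)$ for $\lambda>0$.
\end{prop}

\begin{proof}
The denominator is non-zero by the invertibility just proved. The right-hand side is a coefficientwise
limit of multi-soliton tau-functions, so it is a formal KdV tau-function, equal to $1$ at $T=0$. Such a
function is determined by its wave function along $T=(T_0,0,0,\dots)$. For $\tau$, the wave function divided
by $e^{T_0z}$ is the asymptotic series of
\beq\label{airy}
\psi(z;T_0)={\rm const}\cdot z^{1/2}e^{z^3/3-T_0z}\Ai\bigl(2^{-2/3}(z^2-2T_0)\bigr)=1+O(1/z)\,,
\qquad|\arg z|<\tfrac\pi3
\eeq
(see \cite{KaS}). Put $f=e^{-2z^3/3+2T_0z}$, with $T_0$ small. The shift
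$T_k\mapsto T_k-(2k-1)!!\,z^{-2k-1}$ multiplies $f(w)$ by $(z-w)/(z+w)$. Since
$\frac{z-w}{(w'+w)(z+w')}=\frac1{w'+w}-\frac1{z+w'}$, this amounts to a rank one perturbation of $Kf$.
So for the right-hand side the series in question is the expansion at infinity of
\beq\label{inteq}
1-\frac1{2\pi}\int_\Sigma\frac{f(w)\widetilde\psi(w)\,dw}{z+w}\,,\qquad\text{where}\quad
\widetilde\psi+Kf\widetilde\psi=1\,.
\eeq
For small $T_0$ the last equation has a unique solution with $f\widetilde\psi\in L^2$.

Extend \eqref{airy} to $\CC\setminus(-\overline\Sigma)$ by $\psi(\mathsf jz;T_0)=\psi(z;\mathsf jT_0)$. This
function is bounded and tends to $1$ at infinity. The relation
$\Ai(y)+\mathsf j\Ai(\mathsf jy)+\mathsf j^2\Ai(\mathsf j^2y)=0$ gives
$\psi(-w+i0)-\psi(-w-i0)=if(w)\psi(w)$ for $w>0$, and the other two jumps follow by rotation. By Cauchy's
formula, $\psi$ is the function \eqref{inteq} with $\widetilde\psi=\psi$. This proves the first claim.

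As $\mu$ is dilation invariant, $\D(f(\cdot/\lambda))=\D(f_0(\cdot/\lambda))\,\D(f)$. The first factor is
multiplicative in $\lambda$. Taking $f=e^{-p_1}$, we see that it is smooth, with derivative
$3\,\p_{T_1}\tau(0)=\frac3{24}$ at $\lambda=1$.
\end{proof}

\subsection{The interaction}
Let $X_i$ be the universal covering of $X$, with a chosen lift of a punctured neighbourhood of $u_i$. Then
$\alpha_i$ and $S_i$ are single-valued on $X_i$. For $x$ near $u_i$ and $x'$ near $u_j$, and for a linear combination
$a=\sum a^lz^l$ of our insertions, define
\begin{gather*}
G^{\rm reg}_{ij}=\sum_{k,l}E^{ij}_{kl}\,p_k(\zeta)p_l(\zeta')\,,\qquad
G_{ij}=2\delta_{ij}\log\frac{\zeta-\zeta'}{\zeta+\zeta'}+G^{\rm reg}_{ij}\,,\\
\varpi_i=e^{\frac12G^{\rm reg}_{ii}(x,x)}\frac{d\zeta}{4\pi\zeta}\,,\qquad
\varphi_i=\sum_{k,l}(q_{i,k},a^l)\,p_{k+l}(\zeta)\,.
\end{gather*}

\begin{lemma}\label{phase}
These series converge, and $\varpi_i$, $\varphi_i$ extend holomorphically to $X_i$. The function $e^{G_{ij}}$
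extends meromorphically to $X_i\times X_j$. It is a unit where $x\ne x'$ in $X$, and it is a unit times
$(x-x')^{\alpha_i(x)\cdot\alpha_j(x')}$ near a point where $x=x'$. For any $x'\in X_j$ it is a single-valued
meromorphic function of $\zeta$ in a fixed disc, equal to $1$ at $\zeta=0$.
\end{lemma}

\begin{proof}
Formulas like \eqref{dG} below are known (cf.~\cite{Mi2,XZ}); we include a derivation.
Let $I_i=\p_x^2\alpha_i$ and $\nabla=\p_x+\p_{x'}$. The definition of $E^{ij}_{kl}$ gives
$\nabla G^{\rm reg}_{ij}=4\delta_{ij}/\zeta\zeta'-(I_i(x),I_j(x'))$. Hence $\nabla G_{ij}=-(I_i(x),I_j(x'))$.
Let $I$ be a solution of the system in \eqref{ins}, for instance $I_j$. The skew-symmetry of $V$ shows that
$$
\Gamma_I=\frac{\bigl(I_i(x),(x'-U)I(x')\bigr)}{x-x'}\qquad\text{satisfies}\qquad
\nabla\Gamma_I=-\bigl(\p_xI_i(x),I(x')\bigr)\,.
$$
The operator $\nabla$ is injective on Laurent series in odd powers of $\zeta$ with coefficients depending on
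$x'$, as one sees from the lowest term. Therefore
\beq\label{dG}
\p_xG_{ij}=\Gamma_{I_j}\,.
\eeq
So $(x-x')\p_xG_{ij}^{\rm reg}$ converges, and hence so does $G^{\rm reg}_{ij}$. By \eqref{dG} and symmetry,
$dG_{ij}$ is a closed meromorphic form on $X_i\times X_j$. Its poles are simple, lie on $x=x'$, and have the
integer residues $\alpha_i\cdot\alpha_j$. Also $I_i\,dx$ is holomorphic in $\zeta$. The claims on $e^{G_{ij}}$ follow.
The claim on $\varpi_i$ follows from
\beq\label{self}
(2\pi\varpi_i)^2=\lim_{x'\to x}e^{G_{ii}(x,x')}(x-x')^{-2}\,dx^2\,.
\eeq
For a polynomial insertion, $\varphi_i$ is a finite sum of iterated primitives of components of $I_i$. For
\eqref{ins}, put $x'=\lambda$. The sum $\nabla\varphi_i$ telescopes to $(I_i(x),\p_\lambda I)$, so
$\p_x\varphi_i=-\p_\lambda\Gamma_I$. This is holomorphic on $X_i$ because $\lambda\in P$.
\end{proof}

\subsection{The gas}
Near $u_i$ we now use the coordinate $z=S_i^{1/3}$, an odd function of $\zeta$. The function
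$\widetilde G_{ij}=G_{ij}-2\delta_{ij}\log\frac{z-z'}{z+z'}$ is holomorphic, and odd in each variable. Take
$r$ species of particles, each with the measure $\mu$, and let $i_a$ be the species of the particle $a$. Put
$$
m=\sum_az_a^3\,,\qquad
\W=\exp\Bigl(\frac12\sum_{a,b}\widetilde G_{i_ai_b}(z_a,z_b)+\sum_a\varphi_{i_a}(z_a)\Bigr)=\sum_{k\ge0}\W_k\,.
$$
Here $\W_k$ is homogeneous of degree $k$; it is a polynomial in the odd power sums of each species.
By \eqref{self}, the $n$-particle part of $\W\,d\mu$ is, for given species,
\beq\label{nform}
\frac1{n!}\prod_{a<b}e^{G_{i_ai_b}(x_a,x_b)}\prod_ae^{\varphi_{i_a}(x_a)}\varpi_{i_a}(x_a)\,.
\eeq

\begin{prop}\label{gasformula}
We have $Z(a;\e)=\sum_k\la e^{-m/\e}\W_k\ra/\la e^{-m/\e}\ra$. The $k$th term is a multiple of $\e^{k/3}$, and it
vanishes unless $3\mid k$.
\end{prop}

\begin{proof}
The second sentence follows from dilation and rotation invariance. By Proposition \ref{WK}, $\p/\p T^i_k$
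inserts the sum of $p_k(\zeta_a)$ over the particles of species $i$. The rescaling from $\tau$ to $\tau_i$ replaces
the weight $e^{-p_1}$ by $e^{-h_ip_1/\e}$. The substitution in \eqref{giv} then turns this weight into
$e^{\varphi_i-S_i/\e}$. So $Z$ is the formal integral of $e^{-m/\e}$ times \eqref{nform}, with the expansion and
the averages taken in the linear coordinates $(2h_i/3)^{1/3}\zeta$.

It remains to see that the formal integral is unchanged by odd coordinate changes tangent to the identity.
Let $l\ge1$ and ${\bf p}_j=\sum z_a^j$. The Lie derivative of $\mu$ along $\sum_az_a^{2l+1}\p_{z_a}$ is
$2\sum{\bf p}_j{\bf p}_{2l-j}\,\mu$, summed over odd $j$ with $0<j<2l$. Hence the formal integral of the Lie
derivative of $\prod_a e^{\sum(T_k-\delta_{k1})p_k(z_a)}\mu$ is proportional to
$$
\Bigl(\sum_k\frac{(2k+2l+1)!!}{(2k-1)!!}(T_k-\delta_{k1})\,\p_{T_{k+l}}
+\frac12\sum_{k+k'=l-1}(2k+1)!!\,(2k'+1)!!\,\p_{T_k}\p_{T_{k'}}\Bigr)\tau\,.
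$$
This vanishes by the Virasoro constraints.
\end{proof}

\section{Reduction of the Borel transform to finitely many particles}\label{borel}

To avoid fractional powers of $\e$, we use from now on $24$ independent copies of the gas. Each copy has its
own plane $X$, so particles of different copies neither interact nor collide. We keep the notation
$m$, $\W$, $i_a$. Write $Z^{24}=\sum c_k\e^k$. By Propositions \ref{WK} and \ref{gasformula},
\beq\label{laplace}
\la e^{-\nu m}\,\W_{3k}\ra=C_0\,c_k\,\nu^{-r-k}\,,\qquad C_0\ne0\,.
\eeq

\subsection{Integrating out small particles}

\begin{lemma}\label{bath}
There are $\theta_0>0$ and an integer $q$ with the following property. Let the functions $f_i$ be holomorphic
near $\Sigma_1=\overline\Sigma\cap\{|z|\le1\}$, with $f_i(0)=1$, and depend holomorphically on parameters.
Extend them by zero to the rest of $\Sigma$. Then for $|\lambda|^3<\theta_0$ and $g\in C_c^\infty(\RR)$,
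$$
\Bigl\la g(m)\,\W(\lambda z)\prod f_{i_a}(z_a)\Bigr\ra=\int_0^\infty g^{(q)}(\kappa)\,b(\kappa)\,d\kappa\,.
$$
The function $b$ is jointly continuous, and holomorphic in $\lambda$ and the parameters. The limit $\eta\to0$
is locally uniform.
\end{lemma}

\begin{proof}
There are centred Gaussian random functions $\xi_i$, holomorphic on a fixed disc and vanishing at $0$, with
$\mathbb E\,\xi_i(z)\xi_j(z')=\widetilde G_{ij}(z,z')$ and $\mathbb E\,e^{c\|\xi\|_\infty^2}<\infty$ for some $c>0$.
Indeed, fix a small $\rho$. For every monomial $\beta z^kz'^l$ of every $\widetilde G_{ij}$ take an independent
standard complex Gaussian $\mathsf w$. Add $(\beta\rho^{k+l}/2)^{1/2}\,\mathsf w\,(z/\rho)^k$ to $\xi_i$ and
$(\beta\rho^{k+l}/2)^{1/2}\,\overline{\mathsf w}\,(z/\rho)^l$ to $\xi_j$. The coefficients are summable, so the
exponential moment is finite by Jensen's inequality.

Now $\W=\mathbb E\prod_a e^{\xi_{i_a}(z_a)+\varphi_{i_a}(z_a)}$. For $\eta>0$ the factor $g(m)$ bounds the number of
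particles, so $\mathbb E$ commutes with $\la\,\cdot\,\ra_\eta$. For fixed $\xi$, the Laplace transform of the
distribution of $m$ is a product of determinants with weights
$f=e^{-\nu z^3+\xi_i(\lambda z)+\varphi_i(\lambda z)}f_i(z)$. For $\re\nu\ge0$ and $j\le0$ we have
$$
\log(1+[f]_j)\le2^j\bigl(C'+C|\lambda|\,\|\xi\|_\infty\bigr)+\min(2,8^j|\nu|)\,,
$$
where $C'$ is locally bounded in the parameters and $C$ does not depend on them. By Lemma \ref{det}, the
Laplace transform converges as $\eta\to0$ and is bounded by
$C''(1+|\nu|)^C\exp(C|\lambda|^2\|\xi\|^2_\infty)$. For small $\lambda$ this bound has finite expectation. We take
$q>C+1$, and let $b$ be the inverse Laplace transform of $(-\nu)^{-q}$ times the expectation of the limit.
\end{proof}

\begin{prop}\label{density}
The series $\Phi(s)=C_0\sum_kc_k\,s^{r+k-1}/(r+k-1)!$ converges for $|s|<\theta_0$. For test functions $g$ supported
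in $(0,\theta_0)$ we have $\la g(m)\W\ra=\int g(s)\Phi(s)\,ds$.
\end{prop}

\begin{proof}
Apply Lemma \ref{det} to $e^{-\nu z^3}(1+\sum_{l=1}^ky_lz^l)$ and take Taylor coefficients in the $y_l$. This
shows that $\la e^{-\nu m}\W_k\ra_\eta$ converges on $\re\nu\ge1$, with a uniform polynomial bound. So we may invert
\eqref{laplace}, and $\la g(m)\W_{3k}\ra$ is the integral of $g$ against the $k$th term of $\Phi$.
Suppose that $g$ is supported in $(0,\theta)$ with $\theta<\theta_0$. Rescaling gives
$\la g(m)\W\ra=\theta^r\la g(\theta m)\W(\theta^{1/3}z)\ra$, where now all particles lie in $\Sigma_1$.
By the holomorphy in $\lambda$ in Lemma \ref{bath}, this is the sum of the convergent series
$\sum_k\la g(m)\W_k\ra$. Taking $g\ge0$ with support close to $\theta_0$ gives the convergence of $\Phi$.
\end{proof}

\subsection{A moving threshold}\label{threshold}
Choose $\delta\le1$ so that the points of $P$ are at least $10\delta$ apart. Choose $\varrho<\theta_0$ so small
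that $z$ is a coordinate over the closure of the neighbourhood $\Delta_i=\{|S_i|<\varrho\}$ of $u_i$, and that
$\Delta_i$ lies within $\delta/10$ of $u_i$. Fix $s_*\in(0,\varrho/4)\setminus\Omega$. We shall continue $\Phi$ from $s_*$.

Let $N$ be a large integer and let $0<\theta_1<s_*/(N+1)$. Both will be chosen later. Let $\chi$ be smooth, equal to
$1$ on $(-\infty,N]$ and to $0$ on $[N+1,\infty)$. Given a configuration and $\theta>0$, let $n$ be the number of
particles with $z_a^3>\theta$, and let $\kappa\theta$ be the sum of $z_a^3$ over the others. The function
$n+\kappa=\sum_a\min(1,z_a^3/\theta)$ is locally Lipschitz in $\theta$, has derivative $-\kappa/\theta$, and tends to $0$
as $\theta\to\infty$. Therefore
\beq\label{unity}
1=\chi(n+\kappa)\big|_{\theta=\theta_1}-\int_{\theta_1}^\infty\kappa\,\chi'(n+\kappa)\,\frac{d\theta}\theta\,.
\eeq
We insert this identity into $\la g(m)\W\ra$, with $g$ supported near $s_*$, and call the two resulting
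contributions {\it type I} and {\it type II}. In both, $n+\kappa\le N+1$. Keep the $n$ large particles
$x_a\in X_{i_a}$. Integrate out the others by Lemma \ref{bath}, with $\lambda=\theta^{1/3}$ and
\beq\label{fi}
f_i(z)=\prod_{a=1}^ne^{G_{ii_a}}(\theta^{1/3}z,x_a)\,.
\eeq

To state the result, write $\theta=e^{w_0}$ and $z_a=\mathsf j^{\,k_a}e^{w_a/3}$, where $k_a\in\{0,1,2\}$ labels the ray.
Let $Y_0$ be the open set of those $(\kappa,w_0,x_1,\dots,x_n)\in\CC^2\times\prod X_{i_a}$ for which
$|\theta|<\varrho$ and the functions \eqref{fi} are holomorphic in all variables near $\Sigma_1$. Put
$$
{\bf S}=\kappa\theta+\sum_{a=1}^nS_{i_a}(x_a)\,,\qquad
\omega=\prod_{a<b}e^{G_{i_ai_b}(x_a,x_b)}\;d\kappa\wedge dw_0\wedge\bigwedge_a\varpi_{i_a}(x_a)\,.
$$
In type I we set $\theta=\theta_1$, and omit the coordinate $w_0$ and the factor $dw_0$. For $b$ holomorphic on $Y_0$ let
\beq\label{J}
J(s,\kappa;b)=\int\frac{b\,\omega}{d{\bf S}\wedge d\kappa}\,.
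\eeq
The integral is taken over the real simplex $\{e^{w_a}\ge\theta\ge\theta_1\}$ in the fibre of $({\bf S},\kappa)$.
By \eqref{nform}, \eqref{unity} and Lemma \ref{bath}, for $s$ near $s_*$ the function $\Phi(s)$ is a finite sum of terms
\beq\label{terms}
\int\p_\kappa^{\,q}\bigl[g_n(\kappa)\,J(s,\kappa;b_{\kappa'})\bigr]_{\kappa=\kappa'}\,d\kappa'\,.
\eeq
Here $g_n(\kappa)$ is $\chi(n+\kappa)$ or $-\kappa\chi'(n+\kappa)$, and $\kappa'\mapsto b_{\kappa'}$ is a continuous
family of holomorphic functions on $Y_0$, which includes the factors $\theta^r$ and $e^{\varphi_{i_a}}$. The variable
$\kappa'\ge0$ runs over a compact interval on which $n+\kappa'\le N+1$. In type II we also have $n+\kappa'\ge N$.
In type I we have $n\ge1$, since $(N+1)\theta_1<s_*$. In both types $\theta\le s_*/N$ on the simplex over $s_*$.

\subsection{Closing the cycles}\label{closing}
Embed each $X_i$ holomorphically in $\CC$. In this embedding, let $\ell_a$ be the difference between $x_a$ and the
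point of $X_{i_a}$ with $w_a=w_0$. In type II let also $\ell_0=\theta-\theta_1$. These functions are holomorphic on
$Y_0$ and define the faces of the simplex. Let $Y$ be the covering of $Y_0\cap\{\prod\ell_a\ne0\}$ whose points
carry a choice of all $\log\ell_a$.

The Pochhammer cycle \cite{Be} is a compact cycle in the fibre of $Y$, which can be taken arbitrarily close to
the simplex. For a form holomorphic near the simplex, its integral against $\prod\ell_a^{\beta_a}$ over this cycle
is $\prod(1-e^{2\pi i\beta_a})$ times the same integral over the simplex. Differentiate once in each $\beta_a$ at
$0$. We see that \eqref{J} is an integral over the Pochhammer cycle, with $b$ replaced by
${\rm const}\cdot b\prod\log\ell_a$. So we may assume that \eqref{J} is taken over this cycle, and that $b$ is
holomorphic on $Y$.

\section{Motion of the particles}\label{motion}

\subsection{Paths on the surface of charges}
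Let $\X$ be the Riemann surface of pairs $(x,\gamma)$ with $x\in X$ and $\gamma\in\Lambda_x$ admissible. It covers
$X$, and $S=S_\gamma(x)$ is a holomorphic function on it. The {\it length} of a path in $\X$ is $\int|dS|$. Cut $X$
along disjoint parallel rays issuing from the points of $P$. A {\it sheet} is the closure in $\X$ of a lift of the
cut plane. A subset of $\X$ is {\it finite-sheeted} if it lies in finitely many sheets.

An arc in $\CC$ is {\it monotone} if its velocity stays in a closed sector of opening $2\pi/3$. Its length is then at
most twice the distance between its ends, and its argument about a point not on it varies in an interval of
length at most $2\pi$. A path in $\CC$ is {\it of class $(L,M)$} if it has length $\le L$ and consists of at most $M$
monotone arcs. We use the same words for a path in $\X$, applying them to its image under $S$.

We shall use the following observation twice. Let $f$ range over a compact family of non-zero holomorphic functions
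on a disc. Then $\int|f\,dx|\ge c>0$ along all paths from the centre to a fixed smaller concentric circle. Indeed,
the integral is at least $\int\min_{|x|=u}|f|\,du$, which is positive and continuous in $f$.

\begin{lemma}\label{infinity}
There is $R$ such that, for every finite-sheeted $\K$ and all $L,M$, the paths of class $(L,M)$ over $|x|\ge R$ that
start in $\K$, on components where $S$ is non-constant, stay in a finite-sheeted set.
\end{lemma}

\begin{proof}
Put $w=\log x$. It suffices to treat one non-constant period $S$ on $\re w\ge\log R$ and a monotone arc starting
in $|\im w|\le B$. We must bound $\im w$ along it, uniformly in the arc.

The functions $\p_wS_\gamma$ satisfy a monic linear differential equation in $w$, of order $n_0$ say, whose
coefficients are holomorphic in $x$ for $R/10<|x|\le\infty$. Its exponents are real, because $V$ has real
eigenvalues. Put $\rho(w)=\sum_{j=1}^{n_0}|\p_w^jS|>0$. The Levelt normal form at a regular singular point gives
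\beq\label{levelt}
\rho(w)\asymp\sum_\mu e^{\mu\re w}\,|P_\mu(w)|\qquad(\re w\ge\log R)\,,
\eeq
with finitely many real $\mu$ and non-zero vector polynomials $P_\mu$. In particular $\rho\ge ce^{\mu\re w}$ for each
$\mu$. Mark points $w^0,w^1,\dots$ on the arc, where $w^0$ is the initial point and $w^{j+1}$ is the first later point
at distance $1$ from $w^j$. By the observation above, the piece from $w^j$ to $w^{j+1}$ has length $\ge c\rho(w^j)$.
If some $\mu\ge0$, the number of pieces is bounded and we are done.

Suppose that all $\mu<0$. Then $S$ has a limit $S_\infty$ along horizontal lines, and integrating \eqref{levelt}
gives $|S-S_\infty|\le C\rho$. Since the arc is monotone,
$$
\sum_{j\le l<k}\rho(w^l)\le C\bigl(\rho(w^j)+\rho(w^k)\bigr)\qquad(j<k)\,.
$$
So each dyadic interval contains boundedly many of the numbers $\rho(w^j)$. All of them except the last lie between
$ce^{\mu\re w^j}$ and $L/c$. Hence for every $T\ge1$ at most $C_2T$ marked points have $\re w^j\le T+2$, with
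$C_2$ independent of $T$. The pieces that start at the other marked points form at most $C_2T+1$ subarcs, all
lying in $\re w\ge T$.

In any fixed sector $|\im w|\le C_3\re w$ we have $S-S_\infty\sim c\,e^{\mu_0w}w^k$ as $\re w\to\infty$, where
$\mu_0<0$ and $k$ do not depend on $C_3$. So if $T$ is large in terms of $C_3$, then on a monotone arc in this sector
with $\re w\ge T$, the oscillation of $\im w$ is at most $B_0=((k+2)\pi+1)/|\mu_0|$. Choose first
$C_3>B+C_2+(C_2+1)B_0$, and then $T$. As long as our arc stays in $|\im w|\le C_3T$, we get
$|\im w|\le B+C_2T+(C_2T+1)B_0<C_3T$. So it never leaves this strip.
\end{proof}

A {\it walk} is a path in $\X$ that is at rest on the components where $S$ is constant, and that may make finitely
many jumps $\gamma\mapsto\gamma+k\alpha_i$ over $\overline\Delta_i$. It is of class $(L,M)$ if its total length is $\le L$
and each part between jumps consists of at most $M$ monotone arcs.

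\begin{lemma}\label{walk}
The walks of class $(L,M)$ that start in a finite-sheeted set stay in a finite-sheeted set.
\end{lemma}

\begin{proof}
Enlarge $R$ so that $P$ lies in $|x|<R-10$. Divide the walk into steps. A step starting in $|x|\le R+1$ ends when
$x$ first reaches distance $\delta$ from its starting point. A step starting in $|x|>R+1$ ends when $|x|=R$.

One step leads from a finite-sheeted set into a finite-sheeted set. For the second kind of step this is Lemma
\ref{infinity}. For the first kind it holds because the local monodromies have order $\le2$, and each class
$\gamma+\ZZ\alpha_i$ contains only finitely many admissible charges. It remains to bound the number of steps.

Every completed step contains a {\it leg}: a subpath whose projection has diameter $\ge\delta/10$ and lies in the
compact set $\{|x|\le R+2,\ {\rm dist}(x,P)\ge\delta/5\}$. There are no jumps on a leg. Cover this compact set by
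finitely many discs in $X$, and on each disc fix generators $\alpha$ of $\Lambda$ that are continuations of the $\alpha_i$.
Suppose that the charge $\gamma$ of a leg is not in the radical of the pairing. Then $|\gamma\cdot\alpha|\ge1$ for one
of the generators. The corresponding monodromy, a linear operator on the finite-dimensional space of derivatives
of periods, changes $\p_xS_\gamma$ by $(\gamma\cdot\alpha)\,\p_xS_\alpha$, and $\p_xS_\alpha\ne0$. So the norm of
$\p_xS_\gamma$ is bounded below, independently of $\gamma$. Hence the leg has length $\ge c>0$, and at most $L/c$
steps contain such a leg.

The other completed steps form at most $L/c+1$ runs, in which all legs have radical charges. Radical charges are
single-valued on $X$. Two consecutive steps meet at most one $\overline\Delta_i$, and if they do, they stay within $5\delta$
of $u_i$. As no non-zero multiple of $\alpha_i$ is radical, all legs of a run have the same charge $\gamma$. Its period
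is non-constant, so each leg has length $\ge c(\gamma)>0$. If the run starts in a given finite-sheeted set, there are
finitely many possibilities for $\gamma$, and so the number of its steps is bounded. Induction on the runs
finishes the proof.
\end{proof}

\subsection{Trajectories}
By a partition of unity we choose a smooth function $v_0\ge0$ on $\X$ with the following properties.
\begin{itemize}
\item[i)] It vanishes exactly where $dS=0$.
\item[ii)] The quotient $v_0/\p_xS$, taken to be $0$ where $dS=0$, is smooth and bounded by $C\,{\rm dist}(x,P)$.
\item[iii)] We have $v_0=|S|$ for the charges $\pm\alpha_i$ over $\overline\Delta_i$, and $v_0=|x\p_xS|$ near infinity on
each sheet.
\end{itemize}
Let $2\theta_1<\theta_2<\varrho$. Let $\vartheta$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,2\theta_1]$
and to $1$ on $[\theta_2,\infty)$. Put $v=\vartheta(|S|)|S|$ for the charges $\pm\alpha_i$ over $\Delta_i$, and $v=v_0$ elsewhere.

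Let $c:\RR\to\CC$ be a smooth path of class $(L,M)$, equal to $s_*$ for $t\le0$ and constant for $t\ge1$. Fix one of
the terms \eqref{terms} and a value $\kappa$ in its range of integration. A {\it cluster} is a set of particles lying
over the same point of $X$. Its charge is the sum of the charges $\alpha_{i_a}(x_a)$. Suppose that the $n$ particles
are partitioned into clusters with admissible charges. We regard each cluster as a point of $\X$, and consider
the system
\beq\label{flow}
\frac{dx}{d\sigma}=c'(t)\,\frac v{\p_xS}\ \text{ for each cluster},\qquad
\frac{d\theta}{d\sigma}=c'(t)\,\vartheta(|\theta|)|\theta|\,,\qquad
\frac{dt}{d\sigma}=D\,,
\eeq
where $D=\sum_{\rm clusters}v+\kappa\,\vartheta(|\theta|)|\theta|$. It preserves ${\bf S}-c(t)$, and by ii) its solutions
exist for all $\sigma$.

A {\it trajectory} starts with $t\in[-1,0]$, with all clusters single particles, and at a point of the fibre over
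$(s_*,\kappa)$ close to the Pochhammer cycle. It follows \eqref{flow}. At any moment two clusters over the same point
of $X$ may merge, provided that the sum of their charges is admissible. Clusters never split. On a trajectory
${\bf S}=c(t)$. The initial points can be taken to satisfy
\beq\label{initial}
|e^{w_a}|\le\varrho/2\,,\qquad|\theta|\le2s_*/N\,,\qquad\re w_a\ge\re w_0-1\,,\qquad|\im w_a|,\,|\im w_0|\le\e_0\,,
\eeq
with $\e_0>0$ as small as we wish.

\begin{prop}\label{speed}
For all $L,M$ there is a finite set $\Omega_{L,M}\subset\Omega$ with the following property. If $c$ avoids
$\Omega_{L,M}$, there is $D_0>0$, depending only on $c$, such that $D\ge D_0$ on all trajectories whenever
$(N+1)\theta_2\le D_0$.
\end{prop}

\begin{proof}
Call a cluster {\it local} if its particles have so far stayed in their initial $\Delta_i$, and {\it remote} otherwise.
A local cluster has charge $0$ or $\pm\alpha_i$, and it does not move if its charge is $0$. The lengths of the paths
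of all clusters add up to at most $\int|c'|D\,d\sigma\le L$. Before a local cluster reaches $\p\Delta_i$, it and its
predecessors use a length $\ge\varrho/2$. Different local clusters reaching $\p\Delta_i$ have disjoint sets of particles.
So this happens at most $n_1=\lfloor2L/\varrho\rfloor$ times. Hence there are at most $n_1$ remote clusters at any time,
and at most $n_1$ mergers between remote clusters.

Between these mergers a remote cluster performs a walk of class $(L,M)$, whose jumps are the mergers with local
clusters. The fibrewise sums of elements of a finite-sheeted set form a finite-sheeted set. Applying Lemma
\ref{walk} at most $n_1+1$ times, we find a finite union of sheets $\K$ that contains all remote clusters.
It depends only on $L$ and $M$.

On each sheet $S$ extends holomorphically, in a local uniformizer, to the points of $P$. Near infinity it is constant,
or differs from a constant by a function asymptotic to a multiple of $x^\mu\log^kx$, where $(\mu,k)\ne(0,0)$. So $\K$
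carries only finitely many special values. Moreover, by i) and iii), if $v_0\to0$ along a sequence in $\K$, then the
distance from $S$ to these special values tends to $0$. Let $\Omega_{L,M}$ be the set of sums of at most $n_1$ of
them, including the empty sum.

At each remote cluster $v_0\le D+\theta_2$. The local clusters and the term $\kappa\theta$ contribute at most
$D+(N+1)\theta_2$ in modulus to ${\bf S}=c(t)$. So if $D$ and $(N+1)\theta_2$ are both small, then $c(t)$ is close to
$\Omega_{L,M}$. But $c$ stays at a positive distance from this set.
\end{proof}

Since $D_0$ does not depend on $N$, we are still free to choose $N$. Put $A=3/D_0$. Every trajectory has $t\ge2$
at time $A$.

\begin{lemma}\label{stay}
Suppose that $c$ avoids $\Omega_{L,M}$. Then $N$, $\vartheta$ and $\e_0$ can be chosen so that $(N+1)\theta_2\le D_0$ and all
trajectories stay in $Y$.
\end{lemma}

\begin{proof}
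We may assume $\sigma\le A$, since afterwards only $t$ changes. By ii) there is $C_1\ge\max|c'|$, depending only on $c$,
that bounds the rate of change of $\log|\theta|$, and of $\log|S_i(x)|$ for any particle over $\Delta_i$. Define the
{\it core} at time $\sigma$ as the union of the sets $\{|S_i|<\varrho\,e^{-C_1\sigma}\}\subset\Delta_i$. A particle in the core
has been in the core at all earlier times. Choose $N$ so that $(2s_*/N)e^{C_1A}<\varrho\,e^{-C_1A}$. Then $|\theta|<\varrho$,
and the sets $\{|S_i|\le|\theta|\}$ always lie in the core.

The variable $w_0$, and the variable $w_a$ of a particle in the core that has not merged, satisfy the same equation
\beq\label{weq}
\frac{dw}{d\sigma}=c'(t)\,\vartheta(e^{\re w})\,e^{-i\im w}\,.
\eeq
Fix $\theta_2\le D_0/(N+1)$. Taking $\theta_1$ very small, we can arrange that $|\frac d{du}\vartheta(e^u)|\le\e_0$.
Suppose that the real parts of two such variables are within $1$ of each other at some time. Then they are always
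within $2C_1A+1$ of each other. By \eqref{initial} and Gronwall's inequality, their imaginary parts always differ by
less than $1$, if $\e_0$ is small in terms of $C_1A$.

Consider a first merger in the core, of particles $a$ and $b$. Then $z_a=\pm z_b$, so $\re w_a=\re w_b$, and
$\arg(z_a/z_b)$ is within $\frac13$ of a multiple of $2\pi/3$. Hence $z_a=z_b$. The total charge is $\pm2\alpha_i$, which is
not admissible. So there are no mergers in the core.

A pole of \eqref{fi} on $\Sigma_1$ can come only from a particle with $|S_i(x_a)|\le|\theta|$. This particle is in the core,
and the pole is at $\theta^{1/3}z=-z_a$. By \eqref{initial}, $\re w_a$ and $\re w_0$ have been within $1$ of each other. So
$\arg(z_a/\theta^{1/3})$ is within $\frac13$ of a multiple of $2\pi/3$, and the pole is not on $\Sigma_1$. Finally, the
conditions $w_a=w_0$ and $\theta=\theta_1$ fail initially. By uniqueness for \eqref{weq} they fail at all times, so no
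$\ell_a$ vanishes.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\subsection{Residue currents}
Let $n_Y=\dim Y$. A {\it flat} $Q\subset Y$ is a connected component of the set on which the particles in each block of a
given partition lie over the same point of $X$. Flats are closed submanifolds. They form a locally finite family, and
each flat lies in finitely many others. A flat is {\it admissible} if all its clusters have admissible charges. We treat
$Y$ as the flat of codimension $0$, and write $Q'\prec Q$ if $Q'\subset Q$ has codimension $1$.

We use the pseudomeromorphic currents of Andersson and Wulcan \cite[Sections 2 and 3]{AW}. This class contains the
principal value current $[\omega]$. It is closed under $\bar\p$ and under restrictions $1_Q$ to analytic subsets. The
restrictions are local, are invariant under biholomorphisms, and commute with multiplication by smooth forms. The
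{\it dimension principle} says that such a current of bidegree $(*,k)$ vanishes if its support lies in an analytic set of
codimension $>k$.

Define finite-dimensional spaces of currents as follows. Let $\A_Y=\CC\,[\omega]$. Let $\A_{Q'}$ be spanned by the currents
${\rm res}_{Q'}T=1_{Q'}\,dT$, where $T\in\A_Q$ and $Q'\prec Q$. The elements of $\A_Q$ are supported on $Q$ and have
bidegree $(n_Y,{\rm codim}\,Q)$. In particular $d=\bar\p$ on them.

\begin{lemma}\label{res}
For $T\in\A_Q$ we have $dT=\sum_{Q'\prec Q}{\rm res}_{Q'}T$, and
$\sum_{Q''\prec Q'\prec Q}{\rm res}_{Q''}{\rm res}_{Q'}T=0$ for each $Q''$. If $Q$ is not admissible, then $\A_Q=0$.
\end{lemma}

\begin{proof}
Work near a point of $Q$ that lies on no smaller flat. Use the projections $x_a\in X$ as coordinates, and let $\gamma_a$
be the charges of the particles. By Lemma \ref{phase}, $\omega$ is a holomorphic function times the form $\omega_0$ obtained
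by multiplying the coordinate volume form by $\prod(x_a-x_b)^{\gamma_a\cdot\gamma_b}$. The product is over the pairs in the
same cluster. So $T$ is the same function times the current $T_0$ built in the same way from $\omega_0$.

The current $T_0$ is the product of the holomorphic volume form of $Q$ with a current in the transversal coordinates. The
latter has top degree and is supported at the origin. Hence $dT=0$ near our point. So $dT$ is supported on the smaller
flats, and the first identity follows from the dimension principle. The second follows by applying $1_{Q''}$ to $d^2T=0$.

Consider a cluster with $p\ge2$ particles and charge $\gamma$. Multiply the differences of its coordinates by $\lambda>0$.
This multiplies $\omega_0$, and hence $T_0$, by $\lambda$ to the power
$$
\sum_{a<b}\gamma_a\cdot\gamma_b+p-1=\tfrac12\,\gamma\cdot\gamma-1\,.
$$
A top degree current supported at the origin is a combination of derivatives of the Dirac mass, and these scale with
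exponents $\le0$. So $T_0=0$ if $\gamma\cdot\gamma>2$. In that case $T=0$ everywhere, by the dimension principle.
\end{proof}

\subsection{Continuation of the integrals}

\begin{prop}\label{cont}
Let $c$ avoid $\Omega_{L,M}$, and choose the parameters as in Lemma \ref{stay}. Fix a term \eqref{terms} and $\kappa_0$ in its
range of integration. Then $J(s,\kappa;b)$ continues analytically in both variables along the path $(c(t),\kappa_0)$. It
continues to a neighbourhood of this path that does not depend on $b$, and the continuation depends continuously on $b$.
\end{prop}

\begin{proof}
For each flat let $Z_Q\subset\RR\times Q$ be the set where ${\bf S}=c(t)$ and $\kappa=\kappa_0$. For admissible $Q$, the system
\eqref{flow} is a vector field on $\RR\times Q$ that preserves $Z_Q$. Extend it to a smooth vector field $\xi$ on
$\RR\times Y$. Call a point of $Z_Q$ {\it reachable} if some trajectory arrives there with the clusters of $Q$.

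Let $\beta$ be a germ along $Z_Q$ of a smooth form on $\RR\times Y$. Suppose that its support is a compact set of reachable
points and that $d\beta=0$ for $t<2$. By Lemma \ref{stay} we can choose a compactly supported representative on whose
support the flow of $\xi$ exists up to time $A$. Put
$$
\mathsf H_Q\beta=\int_0^A(e^{\sigma\xi})_*\,\iota_\xi\beta\,d\sigma\,.
$$
Cartan's formula gives $d\,\mathsf H_Q\beta=\beta-(e^{A\xi})_*\beta-\mathsf H_Q\,d\beta$. The set $Z_Q$ is invariant, $t$ does not
decrease along it, and every reachable point enters $t\ge2$ within time $A$. Therefore
\beq\label{homotopy}
d\,\mathsf H_Q\beta=\beta\qquad\text{as germs along }Z_Q\cap\{t<2\}\,.
\eeq
The germ of $\mathsf H_Q\beta$ is again supported on a compact set of reachable points.

The map $({\bf S},\kappa)$ is a submersion near the Pochhammer cycle. So near the initial fibre there is a closed smooth
$(n_Y-2)$-form $\beta_0$, supported close to this cycle, which on each nearby fibre is Poincar\'e dual to it. Near the
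simplex two particles lie over the same point only if their charges are equal. Hence $\omega$ is holomorphic on the support
of $\beta_0$, and this support meets no admissible flat other than $Y$. Let $\chi_0(t)$ be smooth, equal to $1$ for $t\le-1$ and
to $0$ for $t\ge0$. Put
$$
\beta_Y=\bigl(\chi_0\beta_0-\mathsf H_Y(d\chi_0\wedge\beta_0)\bigr)\otimes[\omega]\,.
$$
This germ is closed for $t<2$ and equals $\beta_0\otimes[\omega]$ for $t<-1$.

By induction on the codimension we now construct germs $\beta_Q$ along $Z_Q$ of $\A_Q$-valued forms, such that for $t<2$
\beq\label{descent}
d\beta_{Q'}=-\sum_{Q\succ Q'}(-1)^{\deg\beta_Q}\,{\rm res}_{Q'}\beta_Q\,.
\eeq
If $Q'$ is not admissible, both sides are zero. Otherwise the right-hand side is closed for $t<2$, by induction and Lemma
\ref{res}. Its support in $Z_{Q'}$ is compact. It consists of reachable points, since the passage from $Q$ to $Q'$ is an
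allowed merger. So we obtain $\beta_{Q'}$ by applying $\mathsf H_{Q'}$ to the right-hand side and using \eqref{homotopy}. Only
finitely many $\beta_{Q'}$ are non-zero, and they vanish for $t<-1$.

Read each tensor $\beta\otimes T$ as the current $\beta\wedge T$, and let $\Theta=\sum_Q\beta_Q$. This is a current of degree
$2n_Y-2$, which we may represent with support proper over the $t$-axis. By \eqref{descent} and Lemma \ref{res} it is closed
near $Z_Y\cap\{t<2\}$. Its wedge product with any holomorphic $1$-form on $Y$ vanishes. So $b\,\Theta$ is closed there as well.

Push $b\,\Theta$ forward by $(t,{\bf S},\kappa)$. We get a $2$-current on $\RR\times\CC^2$ that is annihilated by $ds$ and
$d\kappa$. It is thus of the form $\widehat J(t,s,\kappa)\,ds\wedge d\kappa$, for a distribution $\widehat J$. It is closed in a
neighbourhood of $\{(t,c(t),\kappa_0):t<2\}$ that does not depend on $b$. There $\widehat J$ is holomorphic in $(s,\kappa)$ and
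locally independent of $t$. For $t<-1$ it equals $\pm J(s,\kappa;b)$. So $\pm\widehat J$ is the required continuation.
It depends continuously on $b$ as a distribution, and hence as a holomorphic function.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $c$ be of class $(L,M)$ and avoid $\Omega_{L,M}$. Cover the range of $\kappa'$ in \eqref{terms} by finitely many of the
neighbourhoods given by Proposition \ref{cont}. We see that each term \eqref{terms}, and hence $\Phi$, continues along $c$.

Now put $a=\sum y_ja_j$. The parameters $y_j$ enter only through the functions $b_{\kappa'}$, and they enter holomorphically.
So the same conclusion holds for all derivatives of $\Phi$ in $y$ at $y=0$. A path from $0$ of bounded length and bounded total
curvature is a union of boundedly many monotone arcs. Inside the disc of convergence we may replace its beginning by a short
broken line from $s_*$. We may also approximate it by smooth paths, because the set to be avoided is finite. These changes
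increase $L$ and $M$ by bounded amounts. Finally, $\p_s^r\Phi/C_0$ is the Borel transform of $Z^{24}$. Hence $Z^{24}$ and all its
derivatives in $y$, taken at $y=0$, are resurgent with singularities over $\Omega$.

Kamimoto and Sauzin \cite[Sections 4 and 5]{KS} proved that a convergent power series in finitely many resurgent series without
constant terms is resurgent, and that its exceptional sets consist of finite sums of elements of the given ones. Since
$Z=1+O(\e)$, this applies to
$$
F(a_1,\dots,a_k;\e)=\tfrac1{24}\,\p_{y_1}\cdots\p_{y_k}\log Z^{24}\big|_{y=0}\,.
$$
As $\Omega$ is a group, the theorem follows. \qed

\section{Further remarks}\label{remarks}

\subsection{The projective plane. Proof of Proposition \ref{div}}
All terms of $F_g$ in \eqref{P2} are non-negative. We bound the term of degree $d=4g$ from below by counting floor diagrams
\cite{FM}. Recall that $N_{g,d}$ is the sum, over labelled floor diagrams of genus $g$ and degree $d$, of the product of the
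squared edge weights times the number of markings.

Take the chain $1\to2\to\dots\to d$, whose $j$th edge has weight $\min(j,d-j)$. The product of its squared weights is at least
$c^gg^{8g}$. For $g<j\le2g$ split the $j$th edge into two parallel edges, of weights $w\in[j/4,j/2)$ and $j-w$. For large $g$ this
gives at least $(cg)^g$ diagrams of genus $g$, and it multiplies the product of squared weights by at least $(cg)^{2g}$. Each of
the last $2g$ vertices carries two ends. Placing all ends last gives at least $(4g)!/4^g$ markings. Thus
$N_{g,4g}\ge c^gg^{15g}$. Dividing by $(13g-1)!$ we get $F_g\ge c^g(2g)!$, with $c>0$ depending on $t_1$ and $t_2$. \qed

\subsection{Open problems}
Theorem \ref{main} makes the alien derivatives of the genus expansion meaningful, and with them its Stokes phenomenon. It leaves
three questions open. First, $\Omega$ is only an upper bound. We do not determine which of its points are singular, nor the Stokes
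constants. Lemma \ref{res} singles out the charges with $\gamma\cdot\gamma\le2$, which suggests a description by the roots of a
Lie algebra attached to $\Lambda$. Second, our argument gives no bound on the growth of the Borel transform at infinity, so it
does not prove Borel summability. Such a bound would give canonical analytic $k$-point functions for $\PP^n$, like those of
\cite{DYZ} for $\PP^1$. Third, we do not know whether resurgence holds when the Stokes matrix is not integral. Both Lemma
\ref{walk} and Lemma \ref{res} depend on this hypothesis.

\begin{thebibliography}{99}

\bibitem{ALM} M.~Alameddine, S.~Laub, O.~Marchal, Borel summation, exact WKB and the direct monodromy problem for the six
Painlev\'e equations. arXiv:2612.07304.

\bibitem{AW} M.~Andersson, E.~Wulcan, Decomposition of residue currents. J. Reine Angew. Math. {\bf 638} (2010).

\bibitem{BJL} W.~Balser, W.~B.~Jurkat, D.~A.~Lutz, On the reduction of connection problems for differential equations with an
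irregular singular point to ones with only regular singularities, I. SIAM J. Math. Anal. {\bf 12} (1981).

\bibitem{Be} F.~Beukers, Algebraic $A$-hypergeometric functions. Invent. Math. {\bf 180} (2010).

\bibitem{BEG} G.~Borot, B.~Eynard, A.~Giacchetto, The factorial growth of topological recursion. arXiv:2409.17838.

\bibitem{CNP} B.~Candelpergher, J.-C.~Nosmas, F.~Pham, Approche de la r\'esurgence. Hermann, 1993.

\bibitem{CI} T.~Coates, H.~Iritani, On the convergence of Gromov--Witten potentials and Givental's formula. arXiv:1203.4193.

\bibitem{DMP} N.~Drukker, M.~Mari\~no, P.~Putrov, Nonperturbative aspects of ABJM theory. JHEP {\bf 11} (2011).

\bibitem{Du} B.~Dubrovin, Painlev\'e transcendents in two-dimensional topological field theory. In: The Painlev\'e Property,
Springer, 1999.

\bibitem{DYZ} B.~Dubrovin, D.~Yang, D.~Zagier, Gromov--Witten invariants of the Riemann sphere. Pure Appl. Math. Q. {\bf 16} (2020).

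\bibitem{Ec} J.~\'Ecalle, Les fonctions r\'esurgentes, I--III. Publ. Math. d'Orsay, 1981--1985.

\bibitem{EGGGL} B.~Eynard, E.~Garcia-Failde, A.~Giacchetto, P.~Gregori, D.~Lewa\'nski, Resurgent large genus asymptotics of
intersection numbers. arXiv:2309.03143.

\bibitem{FZ} B.~Fang, P.~Zhou, Gamma II for toric varieties from integrals on T-dual branes and homological mirror symmetry.
Preprint, 2019.

\bibitem{FM} S.~Fomin, G.~Mikhalkin, Labeled floor diagrams for plane curves. J. Eur. Math. Soc. {\bf 12} (2010).

\bibitem{GMN} D.~Gaiotto, G.~W.~Moore, A.~Neitzke, Spectral networks. Ann. Henri Poincar\'e {\bf 14} (2013).

\bibitem{GGI} S.~Galkin, V.~Golyshev, H.~Iritani, Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures.
Duke Math. J. {\bf 165} (2016).

\bibitem{Gi} A.~Givental, Gromov--Witten invariants and quantization of quadratic Hamiltonians. Mosc. Math. J. {\bf 1} (2001).

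\bibitem{Gi2} A.~Givental, $A_{n-1}$ singularities and $n$KdV hierarchies. Mosc. Math. J. {\bf 3} (2003).

\bibitem{Gu} D.~Guzzetti, Stokes matrices and monodromy of the quantum cohomology of projective spaces. Comm. Math. Phys.
{\bf 207} (1999).

\bibitem{HN} Q.~Hao, A.~Neitzke, A new construction of $c=1$ Virasoro blocks. arXiv:2407.04483.

\bibitem{HKLS} J.~Hu, H.-Z.~Ke, C.~Li, Z.~Su, Gamma conjecture II via global Gamma-I. arXiv:2606.07418.

\bibitem{HK} X.~Hu, H.-Z.~Ke, Gamma conjecture II for quadrics. Adv. Math. (2023).

\bibitem{IILZ} N.~Iorgov, K.~Iwaki, O.~Lisovyy, Yu.~Zhuravlov, Many-faced Painlev\'e I: irregular conformal blocks, topological
recursion, and holomorphic anomaly approaches. arXiv:2505.16803.

\bibitem{IK} K.~Iwaki, O.~Kidwai, Topological recursion and uncoupled BPS structures II: Voros symbols and the $\tau$-function.
Comm. Math. Phys. {\bf 399} (2023).

\bibitem{KaS} V.~Kac, A.~Schwarz, Geometric interpretation of the partition function of 2D gravity. Phys. Lett. B {\bf 257} (1991).

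\bibitem{KS} S.~Kamimoto, D.~Sauzin, Iterated convolutions and endless Riemann surfaces. arXiv:1610.05453.

\bibitem{KM} M.~Kontsevich, Yu.~Manin, Relations between the correlators of the topological sigma-model coupled to gravity.
Comm. Math. Phys. {\bf 196} (1998).

\bibitem{KoS} M.~Kontsevich, Y.~Soibelman, Analyticity and resurgence in wall-crossing formulas. Lett. Math. Phys. {\bf 112} (2022).

\bibitem{KO} I.~Kostov, N.~Orantin, CFT and topological recursion. JHEP {\bf 11} (2010).

\bibitem{Mi1} T.~Milanov, The Eynard--Orantin recursion for the total ancestor potential. arXiv:1211.5847.

\bibitem{Mi2} T.~Milanov, The phase factors in singularity theory. arXiv:1502.07444.

\bibitem{Ni} N.~Nikolaev, Geometry and resurgence of WKB solutions of Schr\"odinger equations. arXiv:2410.17224.

\bibitem{Sa} D.~Sauzin, Nonlinear analysis with resurgent functions. arXiv:1212.4477.

\bibitem{SS} E.~Seiler, B.~Simon, An inequality among determinants. Proc. Nat. Acad. Sci. USA {\bf 72} (1975).

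\bibitem{Te} C.~Teleman, The structure of 2D semi-simple field theories. Invent. Math. {\bf 188} (2012).

\bibitem{XZ} D.~Xiong, J.~Zhou, Spectral curves for semisimple conformal Frobenius manifolds. arXiv:2610.24985.

\end{thebibliography}

\end{document}
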